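\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\zs}{\mathbb Z}\newcommand{\qs}{\mathbb Q}\newcommand{\cs}{\mathbb C}
\newcommand{\ii}{\mathrm i}\newcommand{\mm}{\mathsf m}\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}\newcommand{\cX}{\mathcal X}\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\allowdisplaybreaks

\begin{document}
\title[The $q$-state Potts model on planar triangulations]
{The $q$-state Potts model on planar triangulations:\\
explicit solution, degree and phase diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $q$-state Potts generating function of planar triangulations is known to be
algebraic when $q=2+2\cos(2k\pi/m)$, with $k$ and $m\ge3$ coprime. Bousquet-M\'elou and
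Notarantonio recently showed that its degree is $11$ when $q=3$. We determine the degree
for all these values of $q$: it is
$\frac12\big(m^2\prod_{\ell\mid m}(1-\ell^{-2})-\varphi(m)\big)$. For every other
$q\neq0$, we prove that the series is not D-finite. These results come from a
parametrization by four Lambert series, valid for all $q$.

We also find the asymptotic behaviour of the coefficients for all real $q>0$ in the
ferromagnetic regime. There is one explicit critical point when $q\le4$. As soon as $q>4$,
it opens into an interval on which the exponent is that of trees.
\end{abstract}
\maketitle

\section{Introduction and main results}

Most classical families of planar maps have an algebraic generating function of small
degree. Much less is known when the maps carry a model of statistical mechanics. The first
obstacle is that the functional equations then involve two catalytic variables. Tutte
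overcame it for properly coloured triangulations~\cite{tutte}, and his method was later
extended to the Potts model, which is the subject of this paper.

\medskip
\paragraph{\bf The Potts model.}
Colour the vertices of a map with $q$ colours, and give a weight $\nu$ to each edge whose
ends have the same colour. The total weight is a polynomial in $q$ and $\nu$, so $q$ may be
any complex number. Let $T_i\equiv T_i(\nu,w)$ be the resulting generating function of
near-triangulations of outer degree $i$, where $w$ marks vertices (see
Section~\ref{sec:maps}). We write
\[
 \beta=\nu-1,\qquad \delta=\beta/\nu .
\]
Bernardi and Bousquet-M\'elou proved that $T_i$ is algebraic when
\begin{equation}\label{beraha}
 q=2+2\cos(2k\pi/m),\qquad m\ge3,\quad \gcd(k,m)=1,
\end{equation}
and that $T_1$ is differentially algebraic for all $q$~\cite{BeBM11,BeBM17}. Explicit
polynomial equations were long available only for $q=1$ and $q=2$. The case $q=3$ was
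settled by Bousquet-M\'elou and Notarantonio~\cite{BMN}, through a large computer
elimination: all series $T_i$ have degree $11$ and lie in one extension of $\qs(\nu,w)$, of
genus~$1$. To our knowledge, the degree was not known for any other value of $q$.

\medskip
\paragraph{\bf Any number of states.}
Let $\varphi$ be Euler's function, and put
\[
 N_m=m^2\prod_{\ell\mid m,\ \ell\text{ prime}}(1-\ell^{-2}),\qquad
 d_m=\frac{N_m-\varphi(m)}2 .
\]
A series is \emph{D-finite} if it satisfies a non-trivial linear differential equation in
$w$ with coefficients in $\cs[\nu,w]$. Algebraic series are D-finite.

\begin{Theorem}\label{thm:main}
Let $q$ be a non-zero complex number and $\nu$ an indeterminate.
\begin{enumerate}
\item If $q$ has the form~\eqref{beraha}, then for each $i\ge1$ the series $T_i$ is
algebraic of degree exactly $d_m$ over $\cs(\nu,w)$. All the $T_i$ generate the same
extension, and it has no proper intermediate field. For $m\ge5$, the associated curve in
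$w$ and $T_i$ has genus $3g_m-2+N_m/8$, where $g_m$ is the genus of the modular curve
$X_1(m)$.
\item Otherwise $T_1$ is not D-finite, and in particular is transcendental.
\end{enumerate}
\end{Theorem}

The values $q=1,2,3$ correspond to $m=3,4,6$, so Theorem~1 of~\cite{BMN} is the column
$m=6$ of the following table.
\[
\begin{array}{c|cccccccccc}
m&3&4&5&6&7&8&9&10&11&12\\ \hline
\text{degree}&3&5&10&11&21&22&33&34&55&46\\
\text{genus}& & &1&1&4&4&7&7&16&10
\end{array}
\]
The excluded value $q=0$ corresponds to spanning forests on cubic maps. Their generating
function is not D-finite either~\cite{BMC}.

The proof rests on an explicit solution. With $\Delta_j=1-(q-2)p^j+p^{2j}$, define
\begin{equation}\label{ABCE}
\begin{aligned}
A&=1+2(4-q)\sum_{j\ge1}\frac{p^j}{\Delta_j},&
B&=1-12\sum_{j\ge1}\frac{jp^j(q-2-2p^j)}{\Delta_j},\\
C&=\sum_{j\ge1}\frac{j^2p^j}{\Delta_j},&
E&=\sum_{j\ge1}\frac{j^3p^j(1+p^j)}{(1-p^j)\Delta_j}.
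\end{aligned}
\end{equation}

\begin{Theorem}\label{thm:param}
There is a unique pair of series $U=1+O(w)$ and $p/\beta=w+O(w^2)$ in $\qs[q,\nu][[w]]$
such that
\begin{equation}\label{system}
 \nu-2-2\beta AU+\nu BU^2+8q\nu^2\,\frac C\beta\,U^3=0,\qquad
 w=U^3\Big(\nu\,\frac E\beta\,U-C\Big).
\end{equation}
In terms of these series,
\[
 \partial_wT_1=\frac{1-AU}2 .
\]
\end{Theorem}

The whole series $\sum_iT_iy^i$ is given in Proposition~\ref{prop:sol}.

Several ingredients come from earlier work. The functional equation of
Section~\ref{sec:one} is essentially that of~\cite{BeBM11}. Eynard and Bonnet~\cite{EB}
obtained a similar one from a matrix model, and factored it as we do
in~\eqref{product}. They also computed a degree at the values~\eqref{beraha}, but it is the
degree in terms of the catalytic variable, with $\nu$ and $w$ treated as constants. Elliptic
functions describe the dependence on that variable in loop models~\cite{EK,BBG}. Finally,
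Elvey Price and Zinn-Justin~\cite{EPZJ} parametrized the six-vertex model on maps by theta
functions, and used modularity at roots of unity.

\medskip
\paragraph{\bf Special values of $\boldsymbol\nu$.}
At $\nu=1$, Theorem~\ref{thm:param} reduces to $8qw=U(1-U^2)$ and $\partial_wT_1=(1-U)/2$.
For $q=3$ this is the cubic equation given in~\cite{BMN}. At $\nu=0$, using $T_1=\nu T_2$,
it parametrizes Tutte's series of properly $q$-coloured triangulations:
\[
 w=-C/A^3,\qquad 4\,\partial_wT_2=B/A^2-1 .
\]

\paragraph{\bf Duality.}
The Potts series of near-cubic maps are obtained from the $T_i$ by a birational change of
the variables $(\nu,w)$~\cite[Sec.~2.2]{BMN}. Hence Theorem~\ref{thm:main} holds for them
too.

\medskip
\paragraph{\bf Singularities and asymptotics.}
We determine the asymptotic behaviour of $[w^n]T_1$ for all real $q>0$ and $\nu>1$
(Proposition~\ref{prop:asympt}). If $q=4\cos^2\pi\alpha$ with $0<\alpha<1/2$, the usual
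factor $n^{-5/2}$ occurs except at
\[
 \nu_c=1+\Big(1+\frac{4-q}{3q}\big(2+\alpha^{-2}\big)\Big)^{-1/2},
\]
where it becomes $n^{-1-1/(1-\alpha)}$. For $q=3$ these are the value $1+3/\sqrt{47}$ and
the factor $n^{-11/5}$ of~\cite{BMN}. For $q>4$ there is a whole interval of values of
$\nu$ with a factor $n^{-3/2}$.

\medskip
\noindent{\bf Outline of the paper.}
Section~\ref{sec:prelim} collects definitions and identities on elliptic functions. In
Section~\ref{sec:eq} we characterize the Potts generating function by one functional
equation, valid for all~$q$. We solve it in Section~\ref{sec:sol}, and prove
Theorems~\ref{thm:main} and~\ref{thm:param}. Section~\ref{sec:asympt} contains the
singularity analysis, which also settles the case $q=4$ of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Planar maps and the Potts model}\label{sec:maps}
Maps are planar and rooted, and may have loops and multiple edges. A
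\emph{near-triangulation} is a map whose non-root faces all have degree $3$. The degree of
the root face is the \emph{outer degree}. A near-triangulation with $n$ vertices and outer
degree $i$ has $3n-i-3$ edges. The \emph{Potts polynomial} of a map $M$ is
\begin{equation}\label{FK}
 \mathrm P_M(q,\nu)=\sum_{S}q^{\mathrm c(S)}\beta^{|S|},
\end{equation}
where $S$ runs over the sets of edges and $\mathrm c(S)$ is the number of components of the
spanning subgraph $S$. We set
\[
 T(y)=\sum_{i\ge0}T_iy^i=\frac1q\sum_M\mathrm P_M(q,\nu)\,w^{\mathrm v(M)}y^{\mathrm{drf}(M)},
\]
where $M$ runs over near-triangulations, $\mathrm v$ is the number of vertices and
$\mathrm{drf}$ the outer degree. The one-vertex map without edges gives $T_0=w$. Deleting
the root loop shows that $T_1=\nu T_2$.

\subsection{The Kronecker function}
We refer to~\cite{WW,zagier} for the classical facts used here. Let $\Gamma$ be a lattice
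with Weierstrass functions $\sigma$, $\zeta$ and $\wp(z)=z^{-2}+cz^2+O(z^4)$. For
$s\notin\Gamma$ and $\phi_1\in\cs$, let
\[
 \Phi(z)=\frac{\sigma(z+s)}{\sigma(z)\sigma(s)}\,e^{(\phi_1-\zeta(s))z}
 =\sum_{j\ge0}\phi_jz^{j-1},\qquad \psi=3\phi_4+c .
\]
Then $\Phi(z+\gamma)=\mm(\gamma)\Phi(z)$ for a character $\mm$ of $\Gamma$, the
\emph{multiplier}. Every character that is not of the form $\gamma\mapsto e^{a\gamma}$
arises from exactly one pair $(s\bmod\Gamma,\phi_1)$. Under a rescaling of $\Gamma$, the
quantity $\phi_j$ has weight $j$ and $\psi$ has weight $4$. One has
\begin{equation}\label{classical}
\begin{gathered}
 \Phi(z)\Phi(-z)=\wp(s)-\wp(z),\qquad
 \frac{\Phi'(z)}{\Phi(z)}=\phi_1+\frac{\wp'(z)-\wp'(s)}{2(\wp(z)-\wp(s))},\\
 \Phi''=2\phi_1\Phi'+2(\wp-\phi_2)\Phi .
\end{gathered}
\end{equation}
Expanding at $z=0$ gives
\begin{equation}\label{coeffs}
\begin{aligned}
 2\phi_2&=\phi_1^2-\wp(s),& 6\phi_3&=\phi_1^3-3\phi_1\wp(s)-\wp'(s),\\
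 2\phi_4&=c+2\phi_1\phi_3-\phi_2^2,\qquad& 5\phi_5&=\phi_1\psi-\phi_2\phi_3 .
\end{aligned}
\end{equation}

In the \emph{standard case}, $\Gamma=2\pi\ii\zs+L\zs$, $\mm(2\pi\ii)=1$ and $\mm(L)=e^s$.
We then write
\[
 p=e^{-L},\qquad q=2+2\cosh s,\qquad h=\tanh(s/2),\quad\text{so that } h^2=1-4/q .
\]
Let $\vartheta$ be the odd theta function. For $|\Re z|,|\Re s|<\Re L$,
\begin{equation}\label{fourier}
 \Phi(z)=\frac{\vartheta'(0)\vartheta(z+s)}{\vartheta(z)\vartheta(s)}
 =\frac12\coth\frac z2+\frac12\coth\frac s2-2\sum_{j,n\ge1}p^{jn}\sinh(jz+ns).
\end{equation}
Since $c=\frac1{240}+\sum_{j,n\ge1}j^3p^{jn}$, summing over $n$ identifies the
series~\eqref{ABCE}:
\begin{equation}\label{dictionary}
 \phi_1=\frac A{2h},\qquad \phi_2=\frac B{12},\qquad \phi_3=-\frac{qh}2\,C,\qquad
 \psi=-\frac{qh^2}2\,E .
\end{equation}

The half-periods are $\omega_1=\pi\ii$, $\omega_2=\pi\ii-L/2$ and $\omega_3=-L/2$, and
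$e_i=\wp(\omega_i)$. Let $f_i,f_i',f_i''$ be the values of $\Phi,\Phi',\Phi''$ at
$\omega_i$, multiplied by $e^{s/2}$ if $i\ne1$. Put
\[
 \chi_i=f_i'/f_i,\qquad \mu_i=f_i''/f_i,\qquad \kappa_i=f_i''/f_i',\qquad n_i=\phi_1-\chi_i,
\]
and let $\Sigma_1,\Sigma_2,\Sigma_3$ be the elementary symmetric functions of the $\chi_i$.
In formulas involving half-periods, $\{i,j,k\}=\{1,2,3\}$. By~\eqref{classical},
\begin{equation}\label{half}
 f_i^2=n_jn_k=\wp(s)-e_i,\qquad f_1f_2f_3=n_1n_2n_3=-\tfrac12\wp'(s),\qquad
 e_i-e_j=n_k(\chi_j-\chi_i),
\end{equation}
where the sign of $f_1f_2f_3$ is read at $p=0$. Let
\[
 \Pi_i=(\chi_i-\chi_j)(\chi_i-\chi_k)=(e_i-e_j)(e_i-e_k)/f_i^2 .
\]
The addition formula gives $\wp(s+\omega_i)=e_i+\Pi_i$ and $\wp'(s+\omega_i)=2n_i\Pi_i$. As
$(\log\Phi)''=\wp(z)-\wp(z+s)$, we get
\begin{equation}\label{mu}
 \mu_i=\chi_i^2-\Pi_i=\Sigma_2-2\chi_j\chi_k .
\end{equation}
Finally, substituting~\eqref{half}, $\sum e_i=0$ and $30c=\sum_{i<j}(e_i-e_j)^2$
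in~\eqref{coeffs} yields
\begin{equation}\label{sym}
 6\phi_2=2\phi_1\Sigma_1-\Sigma_2,\qquad 6\phi_3=\phi_1\Sigma_2-2\Sigma_3,\qquad
 8\psi=4\phi_1\Sigma_3+\Sigma_2^2-4\Sigma_1\Sigma_3 .
\end{equation}

\subsection{A differential system}
We stay in the standard case, with $s$ fixed. Let $D=p\,\partial/\partial p$ and
$\eta=E_2(p)/12-\phi_2$, where $E_2$ is the Eisenstein series of weight $2$. For $f$ of
weight $j$, put $\partial f=Df-j\eta f$. This is a derivation.

\begin{Lemma}\label{lem:ode}
We have $\partial\chi_i=\mu_i(\phi_1-\chi_i/2)$, and
\begin{equation}\label{ode}
 \partial\phi_1=3\phi_3,\qquad \partial\phi_2=\tfrac43\psi+2\phi_1\phi_3,\qquad
 \partial\phi_3=2\phi_1\psi,\qquad \partial\psi=12\phi_2\psi-18\phi_3^2 .
\end{equation}
\end{Lemma}
\begin{proof}
The quantities $\phi_1$ and $\chi_i$ are the logarithmic derivatives at $s$ of the four
theta functions, which satisfy the heat equation $D\vartheta=\vartheta''/2$. Moreover
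$(\vartheta'/\vartheta)'=E_2/12-\wp$. Hence
\[
 \partial\phi_1=-\tfrac12\wp'(s)+\phi_1(\phi_2-\wp(s)),\qquad
 \partial\chi_i=-n_i\Pi_i+\chi_i(\phi_2-e_i-\Pi_i).
\]
The first expression is $3\phi_3$ by~\eqref{coeffs}. In the second, use~\eqref{mu} and
$2(e_i-\phi_2)=\mu_i-2\phi_1\chi_i$, which comes from~\eqref{classical}. This gives
$\partial\chi_i$, and then
\begin{gather*}
 \partial\Sigma_1=\phi_1\Sigma_2-\tfrac12\Sigma_1\Sigma_2+3\Sigma_3,\qquad
 \partial\Sigma_2=6\phi_1\Sigma_3-\Sigma_2^2+2\Sigma_1\Sigma_3,\\
 \partial\Sigma_3=\phi_1(4\Sigma_1\Sigma_3-\Sigma_2^2)-\tfrac12\Sigma_2\Sigma_3 .
\end{gather*}
Differentiating~\eqref{sym} gives the last three equations.
\end{proof}

Let $t$ be a new variable, of weight $-1$. Three functions of weight $0$ will play the main
role:
\begin{equation}\label{LWG}
 \Lambda=\phi_1t-3\phi_2t^2+4\phi_3t^3,\qquad W=\phi_3t^3-\psi t^4,\qquad G=\phi_1t .
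\end{equation}
Consider the vector fields $\cE=t\,\partial/\partial t$ and $\cX=t^2(D-\eta\cE)$. If $f$ has
weight $j$ and does not depend on $t$, then $\cX(ft^j)=t^{j+2}\partial f$. Thus~\eqref{ode}
gives
\begin{equation}\label{XL}
 \cX\Lambda=(1-2G)\,\cE W,\qquad \cX W=2\psi t^4\,\cE\Lambda+6\phi_3t^3\,\cE W .
\end{equation}
We denote
\[
 J=\cE\Lambda\,\cX W-\cX\Lambda\,\cE W=t^3p\,\frac{\partial(\Lambda,W)}{\partial(t,p)} .
\]

\section{Functional equations}\label{sec:eq}
In this section $q\neq0$ and $\nu\ne0,1$ are complex numbers.

\subsection{Two catalytic variables}
We start from~\cite[Prop.~2]{BeBM11}, recalled in~\cite[Sec.~3.1]{BMN}, with the edge
variable set to $1$. There is a series $Q\equiv Q(x,y)\in\cs[y][[x,w]]$, equal to $1$ at
$x=w=0$, such that $T(y)=wQ(0,y)$ and
\begin{multline}\label{eqQ}
 Q=1+\frac{Q-1-yQ_1}y+x(Q-1)+y(x+\delta)Q_1Q\\
 +y^2\Big(q+\frac\beta{1-\nu x}\Big)T(y)Q+\frac{\beta y}{1-\nu x}\cdot\frac{wQ-T(y)}x ,
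\end{multline}
where $Q_1=[y^1]Q$. (This series counts maps whose inner faces are triangles and digons,
with $x$ marking digons. There are finitely many such maps with given numbers of vertices
and digons.)

\subsection{One catalytic variable}\label{sec:one}
Write $v=1/y$ and
\[
 I(v)=v^2-v+qyT(y).
\]

\begin{Proposition}\label{prop:char}
The series $I$ is the only element of $v^2-v+wv^{-1}\cs[v^{-1}][[w]]$ for which there
exists $v^*\in1-v+w\,\cs(v)[[w]]$ such that, with $S=v+v^*-1$,
\begin{equation}\label{rel}
 I(v^*)=I(v),\qquad vv^*+I(v)=S+\frac{S^2}q+\frac{SI(v)+qw}\delta .
\end{equation}
\end{Proposition}
\begin{proof}
We first show that $I$ satisfies~\eqref{rel}, by the kernel method as in~\cite{BeBM11}.
Write~\eqref{eqQ} as $\mathcal KQ=R$, and let $S=qx(1-\nu x)/\beta$. Then
\begin{align}
 v\mathcal K-xR&=x^2-x-\delta Q_1-qw/S-I(v),\label{k1}\\
 SR&=v^2-(1+S)v+S(1-x-Q_1)-I(v).\label{k2}
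\end{align}
Put $x=w\hat x$. At $w=0$ the kernel $\mathcal K$ reduces to $1-v-\beta/(v\hat x)$. By the
implicit function theorem, there is a series $\hat x=\beta/(v(1-v))+O(w)$ that cancels
$\mathcal K$. For this value of $x$, the kernel has a second root $v^*=1-v+O(w)$. Both
roots cancel $R$. By~\eqref{k1}, $I(v^*)=I(v)$. By~\eqref{k2}, we then have $v+v^*=1+S$ and
$vv^*+I=S(1-x-Q_1)$. Finally~\eqref{k1} gives $1-x-Q_1=1+S/q+(I+qw/S)/\delta$, which
proves~\eqref{rel}.

Now suppose that two solutions agree modulo $w^n$, with $n\ge1$. The first equation shows
that the two series $v^*$ also agree modulo $w^n$. Let $H(v)\in v^{-1}\cs[v^{-1}]$ and
$\tau(v)$ be the differences of the coefficients of $w^n$ in $I$ and in $v^*$.
Then~\eqref{rel} gives
\[
 (1-2v)\tau=H(v)-H(1-v),\qquad \delta H(v)=(1-v)(\delta-v)\tau .
\]
Eliminating $\tau$, and using $1-\delta=1/\nu$, we find that $v(v-1/\nu)H(v)$ is invariant
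under $v\mapsto1-v$. It has no pole at $1$, hence none at $0$, so it is a polynomial of
degree at most~$1$. By symmetry it is constant, and it vanishes at $1/\nu$. Thus $H=0$.
\end{proof}

\section{Derivation of the series $T(y)$}\label{sec:sol}
In this section $q\ne0,4$, and we choose $s$ with $q=2+2\cosh s$.

\subsection{Elliptic parametrization}
In terms of $p/\beta$ and $U$, the equations~\eqref{system} have polynomial coefficients in
$q$ and $\nu$. At $p/\beta=0$, $U=1$, their Jacobian is a non-zero rational number. This
proves the first claim of Theorem~\ref{thm:param}. Now fix $\nu\neq0,1$ and set
$t=U/(\delta h)$. By~\eqref{dictionary}, the system reads
\begin{equation}\label{sys2}
 1-4h^2\Lambda=\beta^{-2},\qquad qw=2h^2\delta^3W .
\end{equation}
The first equation is equivalent to $h^2\delta^2\Lambda=\delta/2-1/4$. We have to prove that
\begin{equation}\label{goal}
 \partial_wT_1=\tfrac12-\delta h^2G .
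\end{equation}

Define
\[
 F(z)=t\Phi(z)-t^2\Phi'(z),\qquad \xi(z)=t^2\wp(z)+\phi_1t-\phi_2t^2,
\]
and let $F_+$ and $F_-$ be the even and odd parts of $F$. Near $z=0$, that is, as
$\xi\to\infty$,
\begin{equation}\label{Fexp}
 F_+=\xi+\frac W\xi+\frac{W_2}{\xi^2}+O(\xi^{-3}),\qquad F_-^2=\xi-\Lambda+O(\xi^{-1}),
\end{equation}
for some $W_2$. The function $F(z)F(-z)$ is even and elliptic, with poles on $\Gamma$ only.
It is thus a polynomial in $\xi$, and~\eqref{Fexp} identifies it:
\begin{equation}\label{product}
 F_+^2-F_-^2=\xi^2-\xi+\Lambda+2W .
\end{equation}

\begin{Proposition}\label{prop:sol}
Let $X=h^2\delta^2\xi-\delta/2$ and $V=\frac12+\delta(\xi-F_+-hF_-)$, where $p$ and $t$ are
the above series in $w$. Then $I(V(z))=X(z)$.
\end{Proposition}
\begin{proof}
Let $Z=e^z$. By~\eqref{fourier}, the coefficients of $X$ and $V$ in $w$ lie in
$\cs[Z,Z^{-1},(1-Z)^{-1}]$. At $w=0$ we have $V=1/(1-Z)$ and $X=V^2-V$. Inverting $V$, we
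can write $X=\tilde I(V)$, where $\tilde I(v)=v^2-v+O(w)$ has coefficients in
$\cs[v,v^{-1},(1-v)^{-1}]$. We check that $\tilde I$ has the properties listed in
Proposition~\ref{prop:char}.

$\bullet$ \emph{Behaviour at $v=\infty$.} As $z\to0$, \eqref{Fexp} gives
\[
 V^2-V=h^2\delta^2(\xi-\Lambda)-\tfrac14+O(z)=X+O(z).
\]
Since $1/V$ is $z$ times a unit of $\cs[[z,w]]$, each coefficient of $\tilde I-v^2+v$
vanishes at infinity.

$\bullet$ \emph{No pole at $v=1$.} Since $(1+h)/(1-h)=e^s$, the function $F_++hF_-$ is
proportional to $e^sF(z)+F(-z)$. As $F(z+L)=e^sF(z)$, it is invariant under
$z\mapsto-L-z$, which exchanges $Z$ and $Z'=p/Z$. The same holds for $\xi$, hence for $X$
and $V$. By~\eqref{fourier} and the Fourier expansion of $\wp$, both $X$ and $V$ are power
series in $Z$ and $Z'$. (Here $w$ is a power series in $p=ZZ'$.) Being symmetric, they are
power series in $Z+Z'$ and $p$. At $p=0$ we have $V=1+(Z+Z')+\cdots$. Hence $X$ is a power
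series in $V-1$ and $p$, and the coefficients of $\tilde I$ are regular at $1$.

$\bullet$ \emph{The equations~\eqref{rel}.} Take $v=V(z)$ and $v^*=V(-z)$. The first
equation holds because $X$ is even. We have $S=2\delta(\xi-F_+)$, so that
by~\eqref{product},
\[
 vv^*=\frac{(1+S)^2}4-h^2\delta^2F_-^2
 =\frac{(1+S)^2}4-h^2\delta^2\Big(\frac{S^2}{4\delta^2}-\frac{\xi S}\delta+\xi-\Lambda-2W\Big).
\]
Substituting $h^2\delta^2\xi=X+\delta/2$, $1-h^2=4/q$ and~\eqref{sys2} gives the second
equation.
\end{proof}

\subsection{The series $T_1$}
\begin{proof}[Proof of Theorem~\ref{thm:param}]
We expand $S$ in powers of $1/I$ in two ways. As $v\to\infty$, we have $S=O(v^{-2})$.
Dividing $I(v)-I(v^*)=0$ by $v-v^*$ gives
\[
 S=\frac{qw}{vv^*}+\frac{q(T_1-T_2)}{(vv^*)^2}+O(v^{-6}).
\]
By~\eqref{rel} we have $vv^*=-I+O(1)$. Hence $SI+qw=O(v^{-2})$, and so
$vv^*=-I+O(v^{-2})$. As $T_1-T_2=\delta T_1$, we obtain
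\[
 S=-qw/I+q\delta T_1/I^2+O(I^{-3}).
\]
On the other hand, $S=-2\delta(W/\xi+W_2/\xi^2+\cdots)$ with $h^2\delta^2\xi=I+\delta/2$.
Comparing,
\begin{equation}\label{T1}
 T_1=w/2-2h^4\delta^4W_2/q .
\end{equation}

By homogeneity, we may compute $W_2$ at $t=1$. By~\eqref{product}, $2W_2$ is the
coefficient of $1/\xi$ in $F_-^2$. This coefficient is
$(\phi_2-2\phi_3)^2+2(\phi_4-4\phi_5)-c$, and~\eqref{coeffs} gives
\[
 W_2=\phi_1\phi_3t^4-\tfrac25(2\phi_1\psi+3\phi_2\phi_3)t^5+2\phi_3^2t^6 .
\]
Applying $\cE$ and $\cX$, with the help of~\eqref{ode}, one finds
\[
 dW_2=G\,dW+\phi_3t^3\,d\Lambda .
\]
Since $\Lambda$ does not depend on $w$, differentiating~\eqref{T1} gives~\eqref{goal}. The
theorem is thus proved for $q\ne0,4$ and $\nu\neq0,1$. It extends to all values, as both
sides have polynomial coefficients.
\end{proof}

\subsection{The degree}
From now on $\nu$ is an indeterminate. Assume~\eqref{beraha}, so that $e^s$ is a primitive
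$m$-th root of unity. We refer to~\cite{DS} for modular curves. The pairs $(\Gamma,\mm)$
with $\mm$ of order $m$, taken up to scaling, are the non-cuspidal points of $X_1(m)$. The
$\phi_j$, $\psi$ and the Laurent coefficients of $\wp$ are modular forms for $\Gamma_1(m)$.
By the valence formula, a non-zero form of weight $12$ has $N_m/2$ zeros.

Near a cusp, take $\Gamma=2\pi\ii\zs+L\zs$ with $\Re L\to\infty$, and write
$\mm(2\pi\ii)=e^{2\pi\ii\alpha}$ with $0\le\alpha<1$. There are two cases.
\begin{itemize}
\item If $\alpha=0$, we are in the standard case for a conjugate $q'$ of $q$. This gives
$\varphi(m)/2$ \emph{standard cusps}, each with local parameter $p$.
By~\eqref{dictionary}, $\phi_2=1/12$ at these cusps, while $\phi_3$ and $\psi$ have simple
zeros.
\item If $\alpha>0$, then
\begin{equation}\label{cusp}
 \Phi(z)=\sum_{n\in\zs}\mm(L)^{-n}\frac{e^{\alpha(z+nL)}}{e^{z+nL}-1}
 \ \longrightarrow\ \frac{e^{\alpha z}}{e^z-1}.
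\end{equation}
Hence $j!\,\phi_j$ tends to the Bernoulli polynomial $B_j(\alpha)$, and $\psi$ tends to
$\alpha^2(1-\alpha)^2/8\neq0$.
\end{itemize}
The last two equations of~\eqref{ode} form a homogeneous linear system for $(\phi_3,\psi)$,
with holomorphic coefficients. A common zero in the upper half-plane would force both forms
to vanish identically. Therefore \emph{the standard cusps are the only common zeros of
$\phi_3$ and $\psi$}.

Let $\cL_0=\cs(X_1(m))(G)$ be the field of rational functions of weight $0$ in $t$ and the
modular forms. Let $\cL=\cL_0(\beta)$, where $\beta^{-2}=1-4h^2\Lambda$. It contains $\nu$
and $w$, by~\eqref{sys2}. Since $(\beta,w)$ are local coordinates near $p=0$, $U=1$,
substituting the series $p$ and $U$ embeds $\cL$ in $\cs(\nu)((w))$. The Laurent
coefficients of $X$ and $V$ in the variable $z/t$ belong to $\cL$. By
Proposition~\ref{prop:sol}, so do all the series $T_i$.

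\begin{Lemma}\label{lem:degree}
We have $[\cL:\cs(\nu,w)]=[\cL_0:\cs(\Lambda,W)]=d_m$.
\end{Lemma}
\begin{proof}
The element $1-4h^2\Lambda$ is a cubic polynomial in $G$, so it is not a square in $\cL_0$.
This gives the first equality. With $\kappa=1/t$, the second degree is the number of
solutions with $\kappa\ne0$ of
\begin{equation}\label{cubic}
 \Lambda\kappa^3-\phi_1\kappa^2+3\phi_2\kappa-4\phi_3=0,\qquad W\kappa^4-\phi_3\kappa+\psi=0,
\end{equation}
above the points of $X_1(m)$, for generic values of $\Lambda$ and $W$. These solutions are
simple, and none lies above a cusp or an elliptic point.

The resultant of the two polynomials in $\kappa$ is a modular form of weight $12$. Their
leading coefficients are non-zero constants, so its $N_m/2$ zeros count all solutions
of~\eqref{cubic} with multiplicity. A solution with $\kappa=0$ requires $\phi_3=\psi=0$, so
there is one at each standard cusp and no other. There, the linear parts of the two
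equations in $(\kappa,p)$ are $\kappa/4+ap$ and $bp$, with $b\ne0$. The multiplicity is thus
$1$. This leaves $N_m/2-\varphi(m)/2$ solutions.
\end{proof}

\subsection{The series $T_i$}
As $d_m$ need not be prime, an argument is needed to show that each $T_i$ generates $\cL$.

\begin{Lemma}\label{lem:prim}
Every $f\in\cL\setminus\cs(\nu,w)$ generates $\cL$ over $\cs(\nu,w)$.
\end{Lemma}
\begin{proof}
Since $d_3$ and $d_4$ are prime, we assume $m\ge5$. We view $\cL$ as the function field of
a curve over $\cs(\beta)$, given by the first equation of~\eqref{cubic}. A \emph{sheet} is
one of the $d_m$ embeddings of $\cL$, over $\cs(\beta,W)$, in the field of Puiseux series in
$W$ over $\overline{\cs(\beta)}$. Each sheet is centred at a zero of $W$. We first list
these zeros.

At a point of the curve where $\kappa=0$, the function $W$ has a pole. This is clear if
$\psi\ne0$, and at a standard cusp $W$ has order $p^{-3}$. At any other point lying above a
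fixed point of $X_1(m)$, the value of $\kappa$ is transcendental over $\cs$. Then $W=0$
forces $\phi_3=\psi=0$. Hence the sheets are of two types.

(a) Take the standard cusp of $q'$, let $h'$ be the corresponding value of $h$, and put
$u=h't-1$ and $\lambda'=1-4h'^2\Lambda$. Near $p=u=0$, \eqref{dictionary} gives
\begin{equation}\label{local}
 \lambda'=u^2+8p+O(pu,p^2),\qquad W=(\text{unit})\cdot p\,(u+O(p)).
\end{equation}
On the cusp itself, $\lambda'=u^2$, and $W$ has a simple zero for generic $u$. This gives
two sheets. If $q'=q$, one of them is the embedding of $\cL$ in $\cs(\nu)((w))$ described
above, which we call the \emph{main sheet}. If $q'\ne q$, they are conjugate over
$\cs(\beta)((W))$, because $\lambda'=1-(h'/h)^2(1-\beta^{-2})$ is not a square in
$\cs(\beta)$.

(b) The other $d_m-\varphi(m)$ sheets are centred on $t=\phi_3/\psi$, which is a copy of
$X_1(m)$. By~\eqref{local}, $1-4h^2\Lambda$ has a simple zero on this copy, so it is not a
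square there. Hence these sheets all belong to one place of $\cL$, and are conjugate over
$\cs(\beta)((W))$.

Let $f_0$ be the image of $f$ on the main sheet, and let $\mathcal B$ be the set of sheets
on which $f$ has image $f_0$. Then $|\mathcal B|=[\cL:\cs(\nu,w,f)]$ is a proper divisor of
$d_m$. Moreover $\mathcal B$ is stable under conjugation. Since $d_m\ge m\varphi(m)/2$, at
least half of the sheets have type (b). If $\mathcal B$ contained one of them, it would
contain all of them and the main sheet, which is impossible.

Suppose that $|\mathcal B|>1$. Then $\mathcal B$ contains both sheets of some standard
cusp. Let $b$ be a local coordinate on the projective $\beta$-line, at a point where
$\lambda'=0$. By~\eqref{local}, $p$ is an analytic function of $(b,u)$, and $W$ vanishes to
order $3$ in $u$ on $b=0$. By the Weierstrass preparation theorem, the field of meromorphic
germs in $(b,u)$ has degree $3$ over the field of meromorphic germs in $(b,W)$. Its three
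embeddings induce the two sheets of the cusp, and one sheet of type (b). The germ $f$ has
the same image under two of them. As $3$ is prime, it has the same image under the third.
So $\mathcal B$ contains a sheet of type (b), a contradiction. Thus $|\mathcal B|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
At $\nu=1$, the series $T_i$ counts uncoloured near-triangulations, up to a rescaling, and
is irrational~\cite{MNS}. Hence $T_i\notin\cs(\nu,w)$, and Lemmas~\ref{lem:degree}
and~\ref{lem:prim} apply. It remains to compute the genus.

For $m\geq5$, the first equation of~\eqref{cubic} defines a triple cover of $X_1(m)$. It is
smooth where $\kappa\ne0$, being a generic level set of $\Lambda$. A singular point with
$\kappa=0$ would require $\phi_2=\phi_3=0$ and $d\phi_3=0$. This does not happen at a cusp,
since $B_2$ and $B_3$ have no common root. Elsewhere $\psi\neq0$ at such a point, so
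$\phi_1=0$ by~\eqref{ode}. Then $\wp'(s)=0$ by~\eqref{coeffs}, which is impossible as $s$
has order $m$. So the cover is smooth. Its discriminant has weight $6$, hence $N_m/4$
zeros, and the Riemann--Hurwitz formula gives $2g-2=3(2g_m-2)+N_m/4$.
\end{proof}

\subsection{The other values of $q$}
We now assume that $e^s$ is not a root of unity. The idea is that a differential equation
for this value of $q$ would also hold at all the values~\eqref{beraha}.

\begin{Lemma}\label{lem:dense}
Let $P$ be a weighted homogeneous polynomial in $\phi_1,\phi_2,\phi_3,\psi$. If $P$
vanishes identically in the standard case, for this value of $s$, then it vanishes for
every lattice and every non-trivial multiplier of finite order.
\end{Lemma}
\begin{proof}
By analytic continuation and scaling, $P$ vanishes at $(\Gamma,\mm)$ whenever $\mm$ takes
the values $(1,e^s)$ on a suitably oriented basis of $\Gamma$, provided that $\Phi$ is
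defined.

Suppose that $|e^s|=1$, and fix $\Gamma$. These characters form an
$\mathrm{SL}_2(\zs)$-orbit in the torus of unitary characters. Its closure contains
$(1,e^s)$ and is stable under $(a,b)\mapsto(ab,b)$ and $(a,b)\mapsto(a,ab)$. It thus
contains all pairs $(a,e^s)$, and then the whole torus. We conclude by continuity.

Suppose that $|e^s|\ne1$. Take a lattice with a suitably oriented basis
$(\gamma_1,\gamma_2)$ such that $s\gamma_2/(2\pi\ii)\notin\qs\Gamma$. Such lattices are
dense. Let $\mm_n$ take the values $(1,e^s)$ on $(\gamma_1+n\gamma_2,\gamma_2)$. It
corresponds to a pair $(s_n,\phi_{1,n})$ with $s_n=s(\gamma_1+n\gamma_2)/(2\pi\ii)$, and
this sequence has infinitely many limit points modulo $\Gamma$. Since
$\mm_n(\gamma_1)=e^{-ns}$ leaves every compact subset of $\cs^*$, we have
$\phi_{1,n}\to\infty$ along any subsequence on which $s_n$ has a non-zero limit.
By~\eqref{coeffs}, $P$ is a polynomial in $\phi_1$ whose coefficients are elliptic
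functions of $s$. If it were non-zero, its leading coefficient would vanish at all non-zero
limit points, which is absurd. Hence $P$ vanishes for all multipliers on these lattices,
and by continuity on all lattices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) for $q\ne4$]
Assume that $T_1$ is D-finite. By~\eqref{goal}, there is a non-trivial relation
\begin{equation}\label{lin}
 \sum_rc_r\,\partial_W^rG=0,\qquad\text{where}\quad
 \partial_W=J^{-1}(\cE\Lambda\,\cX-\cX\Lambda\,\cE)
\end{equation}
and $c_r\in\cs[1/\beta,W]$. The derivatives $\partial_W^rG$ are rational in $t$, whereas
$1/\beta$ is the square root of a cubic polynomial in $t$. Separating the even and odd parts
in $1/\beta$, we may assume that $c_r\in\cs[\Lambda,W]$.

By~\eqref{ode}, the left-hand side of~\eqref{lin}, multiplied by a power of $J$, is a
polynomial in $\phi_1t$, $\phi_2t^2$, $\phi_3t^3$ and $\psi t^4$. The rules that produce
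this polynomial from the $c_r$ do not involve $s$. Apply Lemma~\ref{lem:dense} to the
coefficient of each power of $t$. We find that the same equation~\eqref{lin} is satisfied by
$G\in\cL_0$, for every $m\ge3$.

Let $\mathbb K=\overline{\cs(\Lambda)}$. The solutions of~\eqref{lin} that are algebraic
over $\mathbb K(W)$ form a finite-dimensional vector space over $\mathbb K$. Their degrees
are therefore bounded. But at level $m$, the series $\partial_wT_1$ is irrational, as one
sees at $\nu=1$, so it has degree $d_m$ by Lemma~\ref{lem:prim}. As it is a power series
over $\cs(\beta)$, its degree does not change when the constants are extended to
$\mathbb K$. So $G$ has degree $d_m$ over $\mathbb K(W)$. Since $d_m\to\infty$, this is a
contradiction.
\end{proof}

\section{Asymptotic results}\label{sec:asympt}
Let $q>0$ and $\nu>1$ be real. By~\eqref{FK}, $[w^n]T_1>0$ for all $n\ge2$. We take
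$s=2\pi\ii\alpha$ with $0<\alpha<1/2$ if $q<4$, and $s\ge0$ otherwise. Define
\begin{equation}\label{lambdas}
 \lambda_1=\lambda_2=1+\frac{4-q}{3q}\,(2+\alpha^{-2})\quad(q<4),\qquad
 \lambda_1=\lambda_2=1+\frac{\pi^2}3\quad(q=4).
\end{equation}
For $q>4$, let $\wp$ be attached to the lattice $2\pi\ii\zs+s\zs$, and define
\[
 \lambda_1=1-\frac{q-4}q\Big(\frac23+4\wp(\pi\ii)\Big),\qquad
 \lambda_2=1-\frac{q-4}q\Big(\frac23+4\wp(\pi\ii+s/2)\Big).
\]
We shall see that $0<\lambda_2<\lambda_1$ in this case. Let $\nu_i=1+\lambda_i^{-1/2}$.

\begin{Proposition}\label{prop:asympt}
The radius of convergence $\rho$ of $T_1$ is its only singularity of modulus $\rho$. There
is a constant $a>0$, depending on $q$ and $\nu$, such that the following holds. If
$\nu\notin[\nu_1,\nu_2]$, then
\[
 [w^n]T_1\sim a\,\rho^{-n}n^{-5/2}.
\]
If $\nu\in[\nu_1,\nu_2]$, then
\begin{equation}\label{rho}
 \rho=\frac{\beta(q-4\beta^2)}{4q^2\nu^3},
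\end{equation}
and
\[
 [w^n]T_1\sim a\,\rho^{-n}\times
 \begin{cases}
 n^{-1-1/(1-\alpha)}&\text{if }q<4,\\
 n^{-2}(\log n)^{-2}&\text{if }q=4,\\
 n^{-3/2}&\text{if }q>4\text{ and }\nu_1<\nu<\nu_2,\\
 n^{-5/3}&\text{if }q>4\text{ and }\nu\in\{\nu_1,\nu_2\}.
 \end{cases}
\]
\end{Proposition}

\noindent{\bf Remarks}\\
1. For $q=1,2,3$ the critical value of $\beta$ is $1/\sqrt{12}$, $1/\sqrt7$ and
$3/\sqrt{47}$, in agreement with~\cite{BCM}, \cite{BeBM11} and~\cite{BMN}. The critical
points for $q=1,2,3,4$ also appear in the matrix model literature~\cite{daul,ZJ}, and the
exponent for $q<4$ was predicted in~\cite{daul,EB}.\\
2. A tree-like phase between two phases of ordinary maps was predicted for large $q$;
see~\cite{ATW}. The proposition shows that it exists exactly when $q>4$.\\
3. For $\nu\notin[\nu_1,\nu_2]$, the radius is characterized in Lemma~\ref{lem:radius}.

\subsection{The critical curves}
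We first locate the zeros of the Jacobian.

\begin{Lemma}\label{lem:J}
Let $\epsilon_i=(e_i-e_j)(e_i-e_k)$. Then
\begin{gather}
 J=t^6\prod_{i=1}^3(f_i'-tf_i''),\qquad f_j''f_k'-f_k''f_j'=(e_k-e_j)f_i'',\label{J}\\
 \partial\kappa_i=\mu_i(\phi_1-\kappa_i/2)-6\phi_3\epsilon_i/f_i'^2.\label{dk}
\end{gather}
Along the curve $t=1/\kappa_i$, we have
\begin{equation}\label{dL}
 \frac{d\Lambda}{d\log p}=6\phi_3\,\epsilon_i\,\frac{f_if_j''f_k''}{f_i''^4}.
\end{equation}
At a point of this curve, the vector $\cX+\frac12\chi_it(1-2G)\cE$ kills $\Lambda$, and
sends $G$ to $-t^3f_if_i'$.
\end{Lemma}
\begin{proof}
By~\eqref{half}--\eqref{sym} and Lemma~\ref{lem:ode}, all these are identities between
rational functions of $\phi_1$, the $\chi_i$ and $t$. The second identity in~\eqref{J} is
$\mu_j\chi_k-\mu_k\chi_j=(\chi_j-\chi_k)\mu_i$. Equation~\eqref{dk} follows by
differentiating $\kappa_i=\chi_j+\chi_k-\chi_j\chi_k/\chi_i$.

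On the curve, we may assume by homogeneity that $t=\kappa_i=1$, that is,
$\chi_j\chi_k=\chi_i(\chi_j+\chi_k-1)$. Substituting this in~\eqref{sym} gives
\begin{gather*}
 \cE\Lambda=n_i(1-2\chi_j)(1-2\chi_k)=f_if_j''f_k''/f_i'^2,\qquad
 \cE W=-\tfrac12\chi_i\,\cE\Lambda,\\
 8\psi-12\chi_i\phi_3=(1-2\phi_1)\chi_i^2,\qquad
 3\phi_3+\tfrac12\chi_i(1-2\phi_1)\phi_1=-\chi_in_jn_k .
\end{gather*}
With~\eqref{XL}, this proves the last claim, and shows that $J=0$ on the curve. Now
$J/t^6$ is a cubic polynomial in $t$, with constant term
$2\psi\phi_1^2-9\phi_3^2=n_1n_2n_3\Sigma_3=f_1'f_2'f_3'$. This proves~\eqref{J}. Finally,
the derivative along the curve is $t^{-2}\cX-t(\partial\kappa_i)\cE$, and~\eqref{dL} follows
from~\eqref{XL} and~\eqref{dk}.
\end{proof}

We now use the real coordinates $p\in(0,p^*)$, where $p^*=e^{-\Re s}$, and $K=ht=U/\delta$.
Put
\[
 \lambda=1-2AK+BK^2+8qCK^3,\qquad \Omega=EK^4-CK^3,\qquad \dot T=(1-\delta AK)/2 .
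\]
Theorem~\ref{thm:param} says that $w=\delta^3\Omega$ and $\partial_wT_1=\dot T$ on the
branch of the level curve $\lambda=\beta^{-2}$ that starts at $(p,K)=(0,1+1/\beta)$.

The quantities $h\phi_1$, $\phi_3/h$, $hf_i$, $f_i'$ and $f_i''/h$ are real analytic in
$(q,p)$, including at $q=4$. Written in terms of them, the identities of
Lemma~\ref{lem:J} extend to $q=4$ by continuity. In particular, with $k_i=\kappa_i/h$,
\begin{equation}\label{jac}
 \frac{\partial(\lambda,\Omega)}{\partial(K,p)}=-\frac{8K^3}{qp}\prod_{i=1}^3f_i'\,(1-k_iK).
\end{equation}
We have $C>0$, since all $\Delta_j$ are positive, and $e_1<e_2<e_3$. Also $hf_1$ and $hf_2$
do not vanish, since $s$ is not congruent to $\omega_1$ or $\omega_2$.

\begin{Lemma}\label{lem:order}
On $(0,p^*)$ we have $f_i'\neq0$ and $0<k_1<k_2<k_3$. For $i=1,2$, let $\cC_i$ be the curve
$K=1/k_i$. The derivative of $\lambda$ along $\cC_i$ never vanishes. As $p$ grows, $\lambda$
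decreases from $+\infty$ on $\cC_1$, and increases from $0$ on $\cC_2$.
\end{Lemma}
\begin{proof}
The expansion $\Phi'(z)=-\sum_{n\in\zs}e^{ns}/(4\sinh^2((z-nL)/2))$ gives
\begin{equation}\label{sums}
 f_i'=\sum_n\cosh(ns)\,r_i(nL),\qquad f_i''=-\sum_n\sinh(ns)\,r_i'(nL).
\end{equation}
Here $r_1(x)=r_2(x)=1/(4\cosh^2(x/2))$ and $r_3(x)=-1/(4\sinh^2(x/2))$. The index $n$ runs
over $\zs$ if $i=1$, and over $\zs+1/2$ otherwise. Thus $f_i'\ne0$ for $q\ge4$. For $q<4$,
we have $f_i'=f_i\chi_i$ with $f_i\ne0$. Jacobi's product formulas express
$\chi_i/\sinh s$ as a sum of real terms of the same sign, so $\chi_i\neq0$.

As $p\to0$, \eqref{sums} gives $k_1\sim4qp$, $k_2=1-2\sqrt p+O(p)$ and
$k_3=1+2\sqrt p+O(p)$. Suppose that the inequalities fail for the first time at $p_0$. If
$k_1(p_0)=0$, then~\eqref{dk} gives $Dk_1=3qC\epsilon_1/f_1'^2>0$ at $p_0$. This is
impossible, because $k_1>0$ before $p_0$. So no $f_i''/h$ vanishes at $p_0$, and the $k_i$
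are distinct by~\eqref{J}, a contradiction.

The derivative of $\lambda$ is non-zero by~\eqref{dL}. Its sign is read as $p\to0$, where
$\lambda\sim3K^2$ on $\cC_1$ and $\lambda\sim12p$ on $\cC_2$.
\end{proof}

By~\eqref{jac}, the map $(\lambda,\Omega)$ is a local diffeomorphism on the region
\[
 \cR=\{(p,K):\ 0<p<p^*,\ 1/k_2<K<1/k_1\}.
\]

\subsection{The end of the region}
We next examine what happens as $p$ tends to $p^*$.

\begin{Lemma}\label{lem:end}
As $p\to p^*$, the function $\lambda$ tends to $\lambda_i$ along $\cC_i$, and all its limit
values on $\cR$ lie in $[\lambda_2,\lambda_1]$. Let $\beta^{-2}$ be in this interval. Near
$p^*$, the level set $\lambda=\beta^{-2}$ of $\cR$ lies on a single arc, along which $w$
tends to the number $\rho$ in~\eqref{rho}. As a function of $w$, $\dot T$ extends
analytically to a slit neighbourhood of $\rho$. With $Y=\rho-w$ and a constant $a\ne0$, we
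have there:
\begin{itemize}
\item $\dot T-\dot T(\rho)\sim aY^{\alpha/(1-\alpha)}$ if $q<4$;
\item $\partial_w\dot T\sim aY^{-1}(\log Y)^{-2}$ if $q=4$;
\item $\dot T\sim aY^{-1/2}$ if $q>4$ and $\lambda_2<\beta^{-2}<\lambda_1$;
\item $\dot T\sim aY^{-1/3}$ if $q>4$ and $\beta^{-2}\in\{\lambda_1,\lambda_2\}$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $M=\Lambda+2W$. By~\eqref{sys2}, the value~\eqref{rho} of $w$ corresponds to $M=1/4$.

$\bullet$ \emph{The case $q<4$.} Here $L\to0$. Since $\Lambda$, $W$, $G$ and $\kappa_it$
have weight $0$, we may multiply the lattice by $2\pi\ii/L$, and rescale $t$ accordingly.
The lattice becomes $2\pi\ii\zs+\tilde L\zs$ with $\tilde L=4\pi^2/L$, and the multiplier
takes the values $e^{2\pi\ii\alpha}$ and $1$ on these generators. Put
$y_1=e^{-\alpha\tilde L}$ and $y_2=e^{-(1-\alpha)\tilde L}$. By~\eqref{cusp}, the $\phi_j$
and $c$ are convergent series in $y_1$ and $y_2$, with $c=\frac1{240}+O(y_1y_2)$ and
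\[
 \Phi=\frac{e^{\alpha z}}{e^z-1}-\frac{y_1}{1-y_1}\,e^{\alpha z}+y_2e^{(\alpha-1)z}
 +O(y_1y_2,y_2^2)
\]
near $z=0$. The half-periods $\omega_1$ and $\omega_2$ now have real part $-\tilde L/2$.
There, the sum~\eqref{cusp} is dominated by a multiple of $e^{\alpha z}$, because
$\alpha<1/2$. Hence $\kappa_1$ and $\kappa_2$ tend to $\alpha$, and $t\to1/\alpha$ uniformly
on the closure of $\cR$.

A term $e^{bz}$ in $\Phi$ contributes $t$ to $G$, $t(1-bt)(1-2bt)$ to $\Lambda$, and
$t(1-bt)^3$ to $M$. At $y_1=y_2=0$ and $t=1/\alpha$, the Bernoulli polynomials give
\[
 \Lambda=\frac16+\frac1{12\alpha^2},\qquad \partial_t\Lambda=\frac{1-\alpha}{2\alpha}\ne0,
 \qquad M=\frac14,\qquad \partial_tM=0 .
\]
The first value gives~\eqref{lambdas}, since $\lambda=1-4h^2\Lambda$. On this level set, $t$
is a convergent series in $y_1$ and $y_2$. It equals $1/\alpha$ when $y_2=0$, because
$e^{\alpha z}$ contributes nothing to $\Lambda$ at $t=1/\alpha$. Therefore
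\[
 M-\tfrac14=\alpha^{-4}y_2\,(1+O(y_1,y_2)),\qquad
 G=\text{const}-y_1/\alpha+O(y_1^2,y_2).
\]
So $-\log Y=(1-\alpha)\tilde L+\text{const}+o(1)$ as $\Re\tilde L\to\infty$. This relation
can be inverted in a half-plane. As $y_2=o(y_1)$, the claim follows.

$\bullet$ \emph{The case $q=4$.} Here $A=1$, $B=E_2(p)$, $C=-DB/24$ and $E=-D^2B/24$. With
$\tilde L=4\pi^2/L$ and $\tilde p=e^{-\tilde L}$, we have
$E_2(p)=12/L-4\pi^2L^{-2}E_2(\tilde p)$. Put $K=Lu$. Then
\begin{align*}
 \lambda&=1-4\pi^2u^2+\tfrac{32}3\pi^2u^3-2Lu(1-2u)(1-4u)+O(\tilde p/L),\\
 \Omega&=\pi^2u^4-\tfrac13\pi^2u^3+Lu^3(\tfrac12-u)-64\pi^6u^4\tilde p/L^2+O(\tilde p/L).
\end{align*}
The sums~\eqref{sums} are Riemann sums. For $i=1,2$, they give
$Lk_i\to2\int|xr_i'|\big/\int r_i=2$. Hence $u\to1/2$ and $\lambda\to1+\pi^2/3$ on the
closure of $\cR$. In this limit $\partial_u\lambda=4\pi^2\ne0$, so that
$u=1/2+O(\tilde p/L)$ on the level set. It follows that $\Omega\to\pi^2/48$, in agreement
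with~\eqref{rho}, and that
\[
 Y\sim\tfrac14\pi^2\delta^3\tilde L^2e^{-\tilde L},\qquad
 \dot T=\tfrac12-\delta\pi^2/\tilde L+O(\tilde p).
\]
These estimates hold in any horizontal half-strip of the $\tilde L$-plane, and can be
differentiated. They give $\partial_w\dot T\sim\delta\pi^2Y^{-1}(\log Y)^{-2}$.

$\bullet$ \emph{The case $q>4$.} Write $L=s+\eps$, with $\eps\to0$. By~\eqref{fourier} and
the quasi-periodicity of $\vartheta$, we have $\Phi=e^z\Psi$, where $\Psi$ is the standard
Kronecker function with parameter $-\eps$. Thus
$\Psi=-1/\eps+\vartheta'/\vartheta+O(\eps)$. Put $1/t=1+\eps u$. Then
$F=t^2e^z(\eps u\Psi-\Psi')$ is analytic in $(\eps,u)$ at $\eps=0$, where it equals
\[
 e^z(\wp(z)-\theta),\qquad\text{with }\theta=u+E_2(e^{-s})/12 .
\]
We use $(\eps,\theta)$ as coordinates. By~\eqref{Fexp}, $\Lambda$ and $W$ are analytic in
them. At $\eps=0$ they equal $\frac16+\theta$ and $\frac1{24}-\frac\theta2$, so that
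$M=1/4$. The factor $f_i'-tf_i''$ of $J$ is a non-vanishing multiple of $F'(\omega_i)$. It
is thus analytic, and at $\eps=0$ it is a non-zero multiple of $e_i-\theta$. Hence $\cC_i$
extends analytically to the point $(0,e_i)$, and $\cR$ ends on the segment
$e_1\le\theta\le e_2$. This gives the values $\lambda_1>\lambda_2$.

Each level curve is parametrized by $\eps$. Since $\partial t/\partial\theta=-\eps t^2$, the
derivative $dW/d\eps$ along it is $\eps J$ times a non-vanishing function. If
$e_1<\theta<e_2$ at $\eps=0$, then $Y$ has order exactly $2$ in $\eps$. Now consider an end
of the segment. The functions $\phi_3$, $f_i$ and all $f_j''$ have a simple pole at
$\eps=0$, so the derivative~\eqref{dL} has a finite non-zero limit. The level curve is thus
transverse to $\cC_i$, and $Y$ has order exactly $3$. In both cases
$\dot T\sim\delta h^2/\eps$, because $G\sim-1/\eps$.
\end{proof}

\subsection{The dominant singularity}
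We can now follow the physical branch up to its first singularity.

\begin{Lemma}\label{lem:radius}
If $\nu<\nu_1$ (resp.\ $\nu>\nu_2$), the radius $\rho$ is the value of $\delta^3\Omega$ at
the unique point of $\cC_1$ (resp.\ $\cC_2$) where $\lambda=\beta^{-2}$, and
$\partial_wT_1$ has a square root singularity at $\rho$. Otherwise, $\rho$ and the
behaviour of $\partial_wT_1$ at $\rho$ are given by Lemma~\ref{lem:end}.
\end{Lemma}
\begin{proof}
For small $w>0$ the point $(p,K)$ lies in $\cR$, since $p\sim\beta w$ and $K\to1+1/\beta$.
By~\eqref{jac}, we can follow its level curve, with $w$ as an analytic parameter, on a
maximal interval $(0,w^*)$. The series $\partial_wT_1$ extends analytically along this
interval. As $w\to w^*$, the point leaves every compact subset of $\cR$. It cannot approach
$p=0$: the bound $\lambda\ge1-2AK+BK^2$ would keep $K$ bounded, and $w$ would approach $0$.
So it accumulates on $\cC_1$, on $\cC_2$, or at $p=p^*$.

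By Lemmas~\ref{lem:order} and~\ref{lem:end}, $\lambda$ maps $\cC_1$ bijectively onto
$(\lambda_1,\infty)$, and $\cC_2$ onto $(0,\lambda_2)$. Hence the three cases occur for
$\nu<\nu_1$, $\nu>\nu_2$ and $\nu\in[\nu_1,\nu_2]$, respectively. The third one is described
by Lemma~\ref{lem:end}.

In the first two cases, the level curve is transverse to $\cC_i$, by
Lemma~\ref{lem:order}. So $u=1-k_iK$ is a local parameter on it. The Jacobian~\eqref{jac}
has a simple zero on $\cC_i$, so $w^*-w$ has order exactly $2$ in $u$. By the last claim of
Lemma~\ref{lem:J}, $\partial_u\dot T$ is a non-zero multiple of $hf_if_i'$, and does not
vanish. This gives a square root singularity.

In all cases $w^*$ is the first singularity on the positive axis. By Pringsheim's theorem,
$\rho=w^*$.
\end{proof}

The proof of the next lemma adapts the composition argument of~\cite[Sec.~5.1]{BMN}, which
is attributed there to a suggestion of Elvey Price.

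\begin{Lemma}\label{lem:unique}
The series $T_1$ has no singularity of modulus $\rho$ other than $\rho$.
\end{Lemma}
\begin{proof}
Let $u(w)=T_1/w$. By compressing the maximal loops of a near-triangulation, it is shown
in~\cite[Sec.~5.1]{BMN} that $u(w)=H(w,u(w))$, where
\[
 H(w,u)=\nu u^2+\frac\nu q\sum_M\frac{w^{\mathrm v(M)-1}}{(1-2u)^{3\mathrm v(M)-5}}\,
 \mathrm P_M\Big(q,1+\frac\beta{1-2\nu u}\Big),
\]
and $M$ runs over loopless near-triangulations of outer degree $2$. This identity is
polynomial in $q$, so it holds for all real $q$. By~\eqref{FK}, $H$ has non-negative
coefficients.

From $u\ge\nu u^2$ we see that $u_0=u(\rho)$ is finite, and then $H(\rho,u_0)=u_0$ by
monotone convergence. Moreover $u'(w)(1-\partial_uH)=\partial_wH>0$ for $0<w<\rho$, so that
$\partial_uH(\rho,u_0)\le1$.

Let $|w_0|=\rho$ with $w_0\ne\rho$. The coefficients of $u$ are positive, so we can choose
$u_1$ with $|u(w_0)|<u_1<u_0$. Let $b=(1-2u_1)/(1-2u_0)>1$. Comparing term by term with
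$H(\rho,u_0)$ shows that $H(b^3\rho,u_1)$ is finite. Thus $H$ is analytic at
$(w_0,u(w_0))$, and at this point
$|\partial_uH|\le\partial_uH(\rho,u_1)<\partial_uH(\rho,u_0)\le1$. By the implicit function
theorem, $u$ is analytic at $w_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:asympt}]
By Lemmas~\ref{lem:radius} and~\ref{lem:unique}, the transfer theorems
of~\cite[Ch.~VI]{FS} apply to $\partial_wT_1$, or to $\partial_w^2T_1$ when $q=4$ and
$\nu=\nu_1$. They give the stated estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) for $q=4$]
Suppose that $T_1$ is D-finite. We may assume that the coefficients of its differential
equation are coprime, so that $T_1$ remains D-finite at $\nu=\nu_1$. At a singular point, a
D-finite function has an asymptotic expansion in terms $e^{P(Y^{-1/r})}Y^b(\log Y)^j$, with
$P$ a polynomial and $j$ a non-negative integer~\cite{FGS}. This is incompatible with
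$\partial_w^2T_1\sim aY^{-1}(\log Y)^{-2}$.
\end{proof}

\section{Final comments}

\paragraph{\bf Exact results.}
The degree $11$ of~\cite{BMN} now has an explanation: a modular form of weight $12$ for
$\Gamma_1(6)$ has twelve zeros, and one of them is absorbed by a cusp. In
Theorem~\ref{thm:main}, $\nu$ is an indeterminate. The degree can drop at special values,
as it does at $\nu=0$ and $\nu=1$, and we have not listed all such values. The second part
of the theorem is proved for $T_1$, hence for $T_2$, but not for the other series $T_i$.

\medskip
\paragraph{\bf Asymptotic results.}
We have treated $T_1$ for $\nu>1$, where its coefficients are positive for every $q>0$.
Theorem~\ref{thm:param} remains valid for $\nu<1$, but positivity may then fail, and a
different argument is needed to locate the dominant singularities. For $q=3$, the range
$0\le\nu\le1$ is covered by~\cite{BMN}.

\end{document}
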